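\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\Y}{\mathcal Y}
\newcommand{\vt}{\vartheta}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\mw}{\mathfrak w}
\newcommand{\mv}{\mathfrak u}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}

\title{Gaussian Fluctuations for Stochastic Porous Media Equations in $\R^3$}
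\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large-scale behaviour of $dX-\Delta X^m\,dt=X\,dW$ in $\R^3$ is determined for all $m>1$ and for a spatially homogeneous noise $W$ of arbitrary strength. The solution issued from a constant $\rho>0$ approaches a stationary solution $X^\rho$ at the rate $t^{-1/4}$. For almost every $\rho$ this rate is exact, the rescaled fluctuations converge to the Edwards--Wilkinson equation with diffusivity $\frac d{d\rho}\E(X^\rho)^m$, and $X^\rho$ rescales to the Gaussian free field. For $m=1$ these conclusions hold only when the noise is weak.

\medskip\noindent\emph{Keywords:} stochastic porous media equation, Edwards--Wilkinson limit, Gaussian free field, Boltzmann--Gibbs principle. \emph{MSC:} 60H15, 35K65, 60F05, 76S05.
\end{abstract}

\section{Introduction}

The subject of this paper is the It\^o equation
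\begin{equation}\label{eq}
dX-\Delta\psi(X)\,dt=X\,dW\ \text{ in }(0,\infty)\times\R^3,\qquad X(0)=\rho ,
\end{equation}
where $\psi(r)=r^m$ with $m>1$, $\rho>0$ is a constant, and
\begin{equation}\label{noise}
W(t,x)=\int_0^t\!\int_{\R^3}e(x-y)\,\beta(ds,dy).
\end{equation}
Here $\beta$ is a space-time white noise and $e\ge0$ is smooth with compact support. No bound is imposed on the size of $e$.

Barbu, R\"ockner and Russo \cite{BRR} solved this equation on $\R^d$, $d\ge3$, for data in the homogeneous space $\mathcal H^{-1}$ and for a noise with summable coefficients. They also proved an extinction result for a fast diffusion exponent. Their approach rests on the monotonicity of $-\Delta\psi$ in $\mathcal H^{-1}$ and on a multiplier estimate for the noise, and the resulting bounds grow exponentially in time. On bounded domains and tori there is an $L^1$ theory \cite{DGG}, and the long-time behaviour on bounded domains was studied in \cite{Gess,DGT}. We ask what the solution in the whole space looks like at large times and distances, when the noise acts everywhere.

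For $m=1$, \eqref{eq} is the equation of the directed polymer, and the answer depends on the strength of the noise. Weak noise gives a stationary limit, while strong noise drives the solution to zero in probability \cite{MSZ}. The fluctuations follow the Edwards--Wilkinson equation, that is, the heat equation with additive white noise, as long as second moments stay bounded \cite{GRZ,CNN,LZ}. Beyond that range even their order of magnitude changes (see \cite{Junk} for the lattice model). The closest results to ours are those of Gu and Li \cite{GL} and of Gerolla, Hairer and Li \cite{GHL}, who treat a nonlinear noise coefficient. There the diffusion is linear, the noise is small, and the proofs start from the mild formulation. For nonlinear diffusions, limit theorems of this kind are classical when the invariant measure is an explicit Gibbs measure \cite{BrR,NS,GOS}. For \eqref{eq} there is no mild formulation, no explicit invariant measure is known, and the diffusion degenerates at $0$.

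In Section 3 we construct the solution and show that its moments grow more slowly than any power of time.

In Section 4 we prove that, for every $\rho$ and every noise strength, there is a stationary solution $X^\rho$ with mean $\rho$ and with moments of all orders, such that
\[
\E|X(t,x)-X^\rho(t,x)|\le Ct^{-1/4}.
\]
The main tool is Lemma \ref{l:seg}. The positive and negative parts of the difference of two solutions annihilate each other, and the $L^1$ contraction limits the total amount annihilated. An $\mathcal H^{-1}$ pairing of the two parts shows that they must then occupy different regions. This restores the $\mathcal H^{-1}$ monotonicity at large scales, however strong the noise is. The picture comes from the coupling method for particle systems \cite{Lig,Rez} and from the segregation of annihilating species found by Bramson and Lebowitz \cite{BL}.

Section 5 contains the main result, Theorem \ref{t:ew}. For almost every $\rho$, the field $L^{1/2}(X(L^2t,Lx)-\rho)$ converges, as $L\to\infty$, to the solution of
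\[
d\Y=D\Delta\Y\,dt+\nu\,d\beta,\qquad D=\frac d{d\rho}\,\E\psi(X^\rho)>0,
\]
where $\nu$ is given by the two-point function of $X^\rho$. Consequently, $X^\rho$ rescales to the Gaussian free field. Thus porous medium diffusion removes the polymer phase transition at the level of the fluctuations. We know of no published result of this type for \eqref{eq}, even with small noise.

We close with the limits of the result. The proof is specific to dimension three, and we do not know whether the exceptional null set of densities is empty (see Remark \ref{r:end}). Convergence is proved for finite-dimensional distributions.

\section{Preliminaries}

We realize $\beta$ on $\Omega=\mathcal S'(\R\times\R^3)$, with its natural filtration $(\F_t)_{t\in\R}$ and the shifts $\tau_{t,x}$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, that of $L^p(\R^3)$ is $|\cdot|_p$, and $B_r$ is the ball of radius $r$ about $0$. Convolutions act on $x$. The covariance of $W$ is $Q(x)=\int e(x+y)e(y)\,dy$. It is even, nonnegative and supported in a ball $B_{r_0}$.

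A random field or measure is \emph{homogeneous} if it is a function of $\beta$ that commutes with the spatial shifts. It is \emph{stationary} if it commutes with all shifts. We omit $x$ in expectations of homogeneous fields, and expectations of integrals against a homogeneous measure are taken per unit volume. The spatial shifts are ergodic, so large-scale averages of a homogeneous field in $L^p(\Omega)$ converge in $L^p(\Omega)$ to its mean.

Let $\vt(x)=c\exp(-\sqrt{1+|x|^2})$ have integral one, and set
\[
\vt_r=r^{-3}\vt(\cdot/r),\qquad \chi_r=\vt_r*\vt_r,\qquad g=\frac1{4\pi|x|},\qquad k_r=g-g*\chi_r .
\]
For $\zeta=\vt_r$ or $\zeta=\chi_r$ we have
\begin{equation}\label{ker}
|\nabla\zeta|\le r^{-1}\zeta,\qquad |D^2\zeta|\le Cr^{-2}\zeta,\qquad \zeta(x+y)\le e^{|y|/r}\zeta(x).
\end{equation}
Moreover $\Delta k_r=\chi_r-\delta_0$ and $g*\chi_r\le C/r$. By Newton's theorem and the Fourier transform,
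\begin{equation}\label{green}
0\le k_r\le g\min(1,Ce^{-|x|/2r}),\qquad |k_r|_1\le Cr^2,\qquad |\nabla k_r|_1\le Cr,\qquad 0\le\widehat{k_r}\le Cr^2 .
\end{equation}

We call $(z,v,A)$ a \emph{triple} on a time interval if
\begin{equation}\label{triple}
dz=\Delta v\,dt+z\,dW-dA\quad\text{in }\mathcal D'(\R^3).
\end{equation}
Here $z,v$ are adapted homogeneous fields whose moments of every order are locally bounded in time, and $A$ is an adapted homogeneous nonnegative measure in $(t,x)$ which charges no time slice.

\begin{lemma}\label{l:two}
Let $(z,v,A)$ and $(z',v',A')$ be triples. Let $k=\chi_h*k'$, where $h>0$ and $k'$ is even, integrable and exponentially decaying. Then
\begin{multline}\label{two}
\E[z\,k*z']\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\E\big[v\,\Delta k*z'+z\,\Delta k*v'+z\,(kQ)*z'\big]dt\\
-\E\int_{t_1}^{t_2}(k*z')\,dA-\E\int_{t_1}^{t_2}(k*z)\,dA'.
\end{multline}
\end{lemma}

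\begin{proof}
Apply It\^o's product rule to the real semimartingales $(\vt_h*z)(t,0)$ and $(\vt_h*k'*z')(t,0)$. Take expectations and use homogeneity to move all the convolutions onto one factor.
\end{proof}

We shall use three classical estimates for the heat equation. Let $\T_N=\R^3/N\mathbb Z^3$ and $2\le p<\infty$. With norms in $L^p((0,\tau)\times\T_N)$,
\begin{equation}\label{maxreg}
\Big\|\int_0^t\Delta e^{(t-s)\Delta}f\,ds\Big\|\le C_p\|f\|,\qquad
\E\Big\|\nabla\sum_j\int_0^te^{(t-s)\Delta}f_j\,db_j\Big\|^p\le C_p\,\E\Big\|\Big(\sum_jf_j^2\Big)^{1/2}\Big\|^p,
\end{equation}
where the $b_j$ are independent Brownian motions and the $f_j$ are adapted \cite{LSU,Kry}. The constants do not depend on $\tau$ or $N$. Next, let $\mathcal R_\lambda=(\lambda+\partial_t-D\Delta)^{-1}$ with $\lambda,D>0$. Then $\Delta\mathcal R_\lambda$ is a parabolic singular integral, and it is of weak type $(1,1)$ on $\R\times\R^3$ with constant $C/D$, uniformly in $\lambda$ \cite{FR}.

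The last estimate transfers to stationary fields, as in \cite{Cal}. If $G$ is stationary and $\E|G|+\E|\Delta G|<\infty$, then
\begin{equation}\label{weak}
\PP(|\Delta\mathcal R_\lambda G|>b)\le\frac{C\,\E|G|}{Db},\qquad b>0 .
\end{equation}
To see this, apply the weak type inequality to $G\one_{[-n,n]^4}$, take expectations, divide by $(2n)^4$ and let $n\to\infty$. The cutoff has no effect in the limit, because the kernel of $\Delta\mathcal R_\lambda$ is integrable away from the origin.

\section{Equation \eqref{eq} with constant initial data}

The following hypotheses are in force in the rest of the paper.
\begin{itemize}
\item[(i)] $\psi(r)=r^m$ for $r\ge0$, with $m>1$.
\item[(ii)] $W$ is given by \eqref{noise}, with $e\in C_0^\infty(\R^3)$, $e\ge0$, $e\not\equiv0$.
\end{itemize}
Densities range over $I=(0,\rho_*]$, where $\rho_*$ is fixed but arbitrary. Constants may depend on $m$, $e$ and $\rho_*$.

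\begin{definition}\label{d:sol}
A \emph{solution} on a time interval is a nonnegative field $X$ with continuous paths in $L^1_{\rm loc}(\R^3)$ such that $(X,\psi(X),0)$ is a triple.
\end{definition}

For two solutions $X,X'$ we always write
\[
w=X-X',\qquad u=\psi(X)-\psi(X').
\]
By \emph{the} solution of \eqref{eq} we mean the limit of periodic classical solutions obtained in the next theorem.

\begin{theorem}\label{t:ex}
For $s\in\R$ and $\rho\in I$, the periodic approximations defined below converge to a solution $X_s^\rho$ on $[s,\infty)$ with $X_s^\rho(s)=\rho$. The construction commutes with time shifts, and $X^\rho_s(t)$ depends only on the noise in $[s,t]$. Moreover, for any two members $X,X'$ of this family:
\begin{itemize}
\item[(a)] $\E X_s^\rho=\rho$, and $X_s^\rho$ is nondecreasing in $\rho$;
\item[(b)] there is a measure $A$ such that $(w^+,u^+,A)$ and $(w^-,u^-,A)$ are triples;
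\item[(c)] $\Cov(\psi(X(t,x)),X'(t,y))\ge0$;
\item[(d)] for all $p<\infty$ and $\eta>0$,
\[
\|X_s^\rho(t)\|_p+\Big\|\sup_{t\le r\le t+1}|X^\rho_s(r)\one_{B_1}|_2\Big\|_p\le C_{p,\eta}(1+t-s)^\eta .
\]
\end{itemize}
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{t:ex}.}
Take $s=0$, and let $N$ be a large power of $2$. Define $W^N$ by \eqref{noise}, with $\beta$ restricted to the cube $[-N/2,N/2)^3$ and extended periodically. Then $W^N=W$ on $B_{N/4}$. Let $\psi_N$ be smooth on $(0,\infty)$, equal to $\psi$ on $[0,N]$ and affine on $[2N,\infty)$, with $0<\psi_N'\le\psi'$. Let $X^N$ solve \eqref{eq} on $\T_N$ with $\psi_N$ and $W^N$.

As in \cite{BR,Gess}, the substitution $X^N=e^{W^N}y$ gives
\begin{equation}\label{resc}
\partial_ty=e^{-W^N}\Delta\psi_N(e^{W^N}y)-\tfrac12Q(0)y .
\end{equation}
The coefficients are smooth in $x$ and H\"older continuous in $t$. Since $\psi_N'$ and $r\psi_N''$ are bounded, the maximum principle bounds $|\log y|$ pathwise on bounded time intervals. Hence \eqref{resc} has a unique global positive classical solution, and the comparison principle holds \cite[Ch.~V]{LSU}. The law of $X^N$ is translation invariant, and It\^o's formula yields
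\begin{equation}\label{crude}
\E X^N(t)=\rho,\qquad \E X^N(t)^p\le\rho^pe^{p(p-1)Q(0)t/2},\quad p\ge2 .
\end{equation}

\begin{lemma}\label{l:sup}
For all $\eta>0$ and $q<\infty$, $\ \PP\big(\sup_{[0,N]\times\T_N}X^N>N^\eta\big)=O(N^{-q})$.
\end{lemma}

\begin{proof}
We may assume $\eta\le1/(2m)$. By comparison, we may replace $\rho$ by $K=N^\eta/2$. Set $\Lambda=mK^{m-1}$, so that $\Lambda\le N$, and $Y(t)=X^N(t/\Lambda)/K-1$. As long as $Y\le1$,
\[
dY=\Delta(Y+b(Y))\,dt+\Lambda^{-1/2}(1+Y)\,d\widetilde W,\qquad b(y)=\frac{(1+y)^m-1}m-y,
\]
where $\widetilde W$ has the law of $W^N$. Note that $b(0)=b'(0)=0$.

Fix a large $p$ and a small $\theta\in(0,1)$. Let $\tau$ be the first time at which $\sup_x|Y|=\theta$, or $N^2$ if this is smaller. On $[0,\tau]$ we have $Y=S+Z$, where
\[
S=\Lambda^{-1/2}\int_0^te^{(t-s)\Delta}\big(\one_{s\le\tau}(1+Y)\,d\widetilde W\big),\qquad Z=\int_0^t\Delta e^{(t-s)\Delta}b(Y)\,ds .
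\]
By Burkholder's inequality, for $t\le N^2$,
\[
\|S(t,x)\|_p^2\le\frac C\Lambda\int_0^t\big(1\wedge s^{-3/2}+N^{-3}\big)ds\le\frac C\Lambda .
\]
In the same way, $\|S(t,x)-S(t',x')\|_p^2\le C\Lambda^{-1}(|x-x'|+|t-t'|^{1/2})$. Kolmogorov's criterion on unit cells and the second estimate in \eqref{maxreg} give, on $[0,N^2]\times\T_N$,
\[
\E\big(\sup|S|+\|S\|_{L^p_tW^{1,p}_x}\big)^p\le C\Lambda^{-p/2}N^5 .
\]

We now argue pathwise on $[0,\tau]$. The first estimate in \eqref{maxreg} gives $\|Z\|_{L^p_tW^{1,p}_x}\le C_p\theta\|Y\|_{L^p_tW^{1,p}_x}$. For $\theta$ small, the norms of $Y$ and $Z$ in this space are therefore at most twice that of $S$. Also
\[
(1+\partial_t-\Delta)Z=Z+\operatorname{div}(b'(Y)\nabla Y).
\]
For $p>5$, Duhamel's formula and H\"older's inequality then yield $\sup|Z|\le C\|S\|_{L^p_tW^{1,p}_x}$. Hence $\PP(\tau<N^2)\le C_p\Lambda^{-p/2}N^5$. Since $\Lambda\ge cN^{\eta(m-1)}$ and $p$ is arbitrarily large, the lemma follows.
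\end{proof}

\noindent\textbf{Proof of Theorem \ref{t:ex} (continued).}
Suppose that two classical solutions have the same noise and nonlinearity in some region. By \eqref{resc} and Kato's inequality $\operatorname{sign}(u)\Delta u\le\Delta|u|$, we have there
\begin{equation}\label{kato}
d|w|\le\Delta|u|\,dt+|w|\,dW .
\end{equation}
Apply this to $X^N$ and $X^{2N}$ in $B_{N/4}$, until time $N$ or until one of them exceeds $(2N)^{1/(2m)}$. Up to that time, $|u|\le CN^{1/2}|w|$. Let $\vf$ be $\vt(x/N^{9/10})$ times a smooth cutoff which equals $1$ on $B_{N/8}$ and is supported in $B_{N/4}$. Then
\[
|\Delta\vf|\le CN^{-9/5}\vf+C\exp(-cN^{1/10})\one_{B_{N/4}} .
\]
Hence, for a suitable number $b_N$ which decays faster than any power of $N$, the stopped process
\[
e^{-CN^{-13/10}t}\int\vf|w|\,dx+(N-t)b_N
\]
is a nonnegative supermartingale. The maximal inequality and Lemma \ref{l:sup} give
\begin{equation}\label{cauchy}
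\PP\Big(\sup_{t\le N}\int_{B_{\sqrt N}}|X^N-X^{2N}|\,dx>N^{-q}\Big)=O(N^{-q})\quad\text{for all }q .
\end{equation}

Thus $X^N$ converges a.s. in $L^1_{\rm loc}$, locally uniformly in time, to a field $X$. The same estimate shows that the limit is unchanged if the cube is translated by a fixed vector, so $X$ is homogeneous. By \eqref{crude}, the convergence also holds in $L^p(\Omega;L^p_{\rm loc})$. Therefore $X$ is a solution, (a) holds, and \eqref{kato} passes to the limit. Writing $2A$ for the defect in \eqref{kato}, we obtain (b).

For (c), add a bounded function $h\ge0$ to $\beta$. This adds the source $(e*h)X^N\ge0$ to the periodic equation, and so increases $X^N$. Now condition on the integrals of $\beta$ over the cells of a finite partition. The conditional expectations of $\psi(X^N(t,x))$ and $X'^N(t,y)$ are nondecreasing functions of independent variables, and are positively correlated by Harris' inequality \cite{Har}. Refining the partition and letting $N\to\infty$ gives (c).

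By Lemma \ref{l:sup}, \eqref{cauchy} and homogeneity, $\PP(X(t,x)>N^\eta+1)=O(N^{-q})$ for all $N\ge t$. This proves the first bound in (d). For the second, let $0\le\vf\in C_0^\infty$. It\^o's formula gives
\[
d\int\vf(X^N)^2\le C\int\big(|\Delta\vf|(X^N)^{m+1}+\vf(X^N)^2\big)dt+2\int\vf(X^N)^2dW .
\]
Apply Burkholder's inequality on $[t,t+1]$, let $N\to\infty$ by Fatou's lemma, and use the first bound. \qed

\section{The convergence to the stationary solution}

\begin{theorem}\label{t:stat}
For every $\rho\in I$, the limit $X^\rho=\lim_{s\to-\infty}X_s^\rho$ exists in every $L^p(\Omega)$, $p<\infty$. It is a stationary solution on $\R$, and
\begin{equation}\label{rate}
\E|X_s^\rho(t)-X^\rho(t)|\le C(t-s)^{-1/4}.
\end{equation}
Properties \emph{(a)--(d)} hold for the family enlarged by the $X^\rho$, and \emph{(d)} holds with $\eta=0$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{t:stat}.}
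For $T\ge8$ we set, once and for all,
\[
R=T^{1/3},\qquad \delta=T^{-1/4},\qquad \bar f=\vt_R*f .
\]
Thus $\E[f\,\chi_R*f']=\E[\bar f\,\bar f']$. We write $T^{a+}$ for a quantity bounded by $C_\eta T^{a+\eta}$ for every $\eta>0$. A random variable is \emph{moderate} if each of its moments is $T^{0+}$. If $F,\Theta\ge0$ are moderate, then splitting at $\Theta=T^\eta$ gives
\begin{equation}\label{mod}
\E[F\Theta]\le T^{0+}(\E F+T^{-2}).
\end{equation}

We work on $[0,8T]$, and call $X_s^\rho$ \emph{admissible} if $-8T\le s\le0$. For an admissible pair, put $\ve(t)=\E|w(t)|+T^{-1}$. By (b), $\ve$ is nonincreasing. By (b), (d) and \eqref{mod},
\begin{equation}\label{budget}
2\,\E\int_t^{8T}dA\le\ve(t),\qquad \E|u(t)|+\E w(t)^2\le T^{0+}\ve(t).
\end{equation}

\begin{lemma}\label{l:sum}
For every admissible $X$ and all $r>0$,
\begin{equation}\label{sum}
\int_0^{8T}\Cov\big(\psi(X),\chi_R*\chi_r*X\big)dt\le\frac{CT}r .
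\end{equation}
\end{lemma}

\begin{proof}
Let $X=X_s^\rho$, and let $\pi$ be $\chi_h$ or $\chi_h*\chi_r$. Apply \eqref{two} with $z=z'=X$ and $k=\pi*k_{r'}$. The quantity $\Cov(X,k*X)$ vanishes at time $s$, and it is nonnegative because $\hat k\ge0$. Letting $r'\to\infty$ and using ergodicity, we get, for all $t>s$,
\begin{equation}\label{sum2}
2\int_s^t\Cov(\psi(X),\pi*X)\le|(g*\pi)Q|_1\int_s^t\E X^2 .
\end{equation}
With $\pi=\chi_h$ and $h\to0$, this becomes
\[
2\int_s^t\E[X^{m+1}-\rho X^m]\le|gQ|_1\int_s^t\E X^2 .
\]
Since $m>1$, it follows that $\int_s^t\E X^2\le C(t-s)$. Now take $\pi=\chi_R*\chi_r$ in \eqref{sum2}. The right-hand side is at most $C(t-s)/r$, and the integrand on the left is nonnegative by (c).
\end{proof}

The next lemma says that $w^+$ and $w^-$ hardly coexist at the scale $R$.

\begin{lemma}\label{l:seg}
For every admissible pair and every $t_0\in[0,8T]$,
\begin{equation}\label{seg}
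\int_{t_0}^{8T}\E\big[\ov{u^+}\;\ov{w^-}+\ov{u^-}\;\ov{w^+}\big]dt\le T^{2/3+}\ve(t_0).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{two} to the two triples in (b), with $k=\chi_h*k_R\ge0$ and $h\le1$. The noise term $\E[w^+(kQ)*w^-]$ is nonnegative, and so is $\E[w^+k*w^-](t_0)$. Dropping both, we find
\begin{multline*}
\int_{t_0}^{8T}\E\big[u^+\chi_h*\chi_R*w^-+w^+\chi_h*\chi_R*u^-\big]\\
\le\int_{t_0}^{8T}\E\big[u^+\chi_h*w^-+w^+\chi_h*u^-\big]+\E[w^+k*w^-](8T)+\E\int_{t_0}^{8T}(k*|w|)\,dA .
\end{multline*}
As $h\to0$, the left-hand side tends to that of \eqref{seg}. The first term on the right tends to $0$, because $u$ and $w$ have the same sign.

By \eqref{green}, the sum of the $L^2$ norms of $k$ over the unit cubes is at most $CR^2$, uniformly in $h$. By (d), the supremum of $R^{-2}k*|w|$ over a unit space-time cell is therefore moderate. The $A$-measure of such a cell is moderate too, as one sees by testing \eqref{triple} with a cutoff function. We apply \eqref{mod} on each of the $O(T)$ unit time intervals and use \eqref{budget}. This bounds the last two terms by $T^{0+}R^2\ve(t_0)$.
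\end{proof}

We also have to deal with the degeneracy of $\psi$ at $0$. The idea is that a difference which did not diffuse would be made arbitrarily intermittent by the noise, and this is excluded by (d).

\begin{lemma}\label{l:low}
For every admissible pair and every $t\in[0,8T]$,
\begin{equation}\label{low}
\int_t^{8T}\E\,\ov{|w|}^{\,2}\le C\int_t^{8T}\E\big[\,\ov{|u|}\;\ov{|w|}\,\big]+T^{1/3+}.
\end{equation}
Moreover, there is $c_0>0$, depending only on $Q$, such that
\begin{equation}\label{low2}
\E v\ge c_0\,\E z\quad\text{for every stationary triple }(z,v,0)\text{ with }z,v\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=|w|$, $v=|u|$ and $\lambda=T^{-1}$. Put
\[
f=\vt*z+\lambda,\qquad \Xi=\chi_R*z,\qquad \Phi=f\log f-f .
\]
At $x=0$, It\^o's formula reads
\begin{equation}\label{ent}
d(\Xi\Phi)=\Xi\log f\,df+\frac{\Xi}{2f}\,d[f]+\Phi\,d\Xi+\log f\,d[f,\Xi].
\end{equation}
We take expectations and integrate over $[t,8T]$.

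The boundary terms are $T^{0+}$. So are the terms containing $dA$, by the argument used for Lemma \ref{l:seg}. The drift $\Phi\,\Delta\chi_R*v$ and the last term of \eqref{ent} contribute at most $T^{1+}R^{-2}=T^{1/3+}$.

By \eqref{ker}, $|\nabla\log f|+|\Delta\log f|\le C$ and $\vt*\chi_R\le C\chi_R$. Hence the drift of the first term in \eqref{ent} satisfies
\[
\E[\Xi\log f\ \Delta\vt*v]=\E[(\vt*v)\,\Delta(\Xi\log f)]\ge-C\,\E[\bar v\bar z]-T^{0+}R^{-2}.
\]
Choose $r_1>0$ with $Q\ge Q(0)/2$ on $B_{2r_1}$, and let $n=\int_{B_{r_1}}z\,dx$. Since $Q\ge0$, we have $d[f]\ge cn^2dt$. For every $\gamma>0$, $n^2/f\ge2\gamma n-\gamma^2f$. By \eqref{ker},
\[
\E[\Xi n]\ge c\,\E\bar z^2,\qquad \E[\Xi f]\le C\,\E\bar z^2+C\lambda .
\]
With $\gamma$ small, the expectation of the second term in \eqref{ent} is thus at least $(c\,\E\bar z^2-C\lambda)dt$. This proves \eqref{low}.

For a stationary triple, the same computation with $\Xi=1$ and any $\lambda>0$ gives $0\ge-C\,\E v+c\,\E z-C\lambda$. Letting $\lambda\to0$, we obtain \eqref{low2}.
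\end{proof}

\begin{lemma}\label{l:rel}
For every admissible pair with the same density $\rho$,
\begin{equation}\label{rel}
\E|w(6T)|\le C\delta,\qquad \int_{5T}^{8T}\E\,\ov{|w|}^{\,2}dt\le CT\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $H(t)=\int_t^{8T}\E\,\ov{|w|}^{\,2}$, and fix $t_0\le4T$. For $t\ge t_0$ and $r>0$, apply \eqref{two} on $[t,8T]$ with $z=z'=w$ and $k=\chi_R*k_r$. We have $0\le\hat k\le Cr^2\hat\chi_R$ and $0\le k\le C/R$, so
\[
2\int_t^{8T}\E[\bar u\bar w]\le Cr^2\,\E\bar w(t)^2+2\int_t^{8T}\E[u\,\chi_R*\chi_r*w]+\frac CR\int_t^{8T}\E w^2 .
\]
Since $\E w=0$, the middle integrand is a covariance. Expand it, drop the two mixed terms by (c), and use \eqref{sum}. This bounds the middle term by $CT/r$. By \eqref{budget}, the last term is $T^{2/3+}\ve(t_0)$. Also
\[
\ov{|u|}\;\ov{|w|}=\bar u\bar w+2\big(\ov{u^+}\;\ov{w^-}+\ov{u^-}\;\ov{w^+}\big).
\]
Combining these facts with \eqref{seg} and \eqref{low}, we get, for a.e. $t\ge t_0$ and all $r>0$,
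\[
H(t)\le Cr^2|H'(t)|+\frac{CT}r+\mathcal E,\qquad \mathcal E=T^{2/3+}\ve(t_0)+T^{1/3+}.
\]
Minimizing in $r$ gives $H\le CT^{2/3}|H'|^{1/3}+\mathcal E$. If $H(t_0+T)>2\mathcal E$, then $(H^{-2})'\ge cT^{-2}$ on $[t_0,t_0+T]$. In all cases, therefore,
\[
T\big(\E|w(t_0+2T)|\big)^2\le H(t_0+T)\le CT^{1/2}+T^{2/3+}\ve(t_0).
\]
We use this three times. With $t_0=0$ it gives $\ve(2T)\le T^{-1/6+}$. With $t_0=2T$ it then gives $\ve(4T)\le T^{-1/4+}$. With $t_0=4T$ the last term is $T^{5/12+}$, and \eqref{rel} follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t:stat} (continued).}
After a shift in time, \eqref{rel} gives
\[
\E|X_s^\rho(t)-X_{s'}^\rho(t)|\le C(t-s)^{-1/4}\quad\text{if }\ t-s\le t-s'\le2(t-s).
\]
By interpolation with (d), the $L^p(\Omega)$ norm of this difference is at most $C_p(t-s)^{-1/(8p)}$. Summing over dyadic values of $t-s$, we obtain the limit $X^\rho$, estimate \eqref{rate}, and moment bounds which are uniform in time. The second bound in (d) follows from these, as in Section 3.

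By \eqref{kato} and Burkholder's inequality, the convergence also holds in probability in $L^1_{\rm loc}$, locally uniformly in time. Hence $X^\rho$ is a stationary solution, and (a)--(d) pass to the limit. \qed

\medskip
Dividing \eqref{sum2} by $t-s$ and letting $s\to-\infty$, we see that $X^\rho$ satisfies \eqref{sum}. The proofs of Lemmas \ref{l:seg}--\ref{l:rel} used only (a)--(d) and \eqref{sum}. \emph{From now on the solutions $X^\rho$ are also called admissible}, and these lemmas apply to them.

\section{The Gaussian fluctuations}

Set
\[
\Psi(\rho)=\E\psi(X^\rho),\qquad \nu^2=\nu(\rho)^2=\int_{\R^3}Q(x)\,\E[X^\rho(0,0)X^\rho(0,x)]\,dx=\E(e*X^\rho)^2 .
\]
The function $\Psi$ is nondecreasing, and $0<\nu<\infty$. For $L\ge1$, $t\ge0$ and $\vf\in\mathcal S(\R^3)$, let
\[
\Y^L_t(\vf)=L^{1/2}\int_{\R^3}\big(X_0^\rho(L^2t,Lx)-\rho\big)\vf(x)\,dx .
\]

\begin{theorem}\label{t:ew}
Assume \emph{(i)} and \emph{(ii)}. For Lebesgue-almost every $\rho>0$, the derivative $D=\Psi'(\rho)$ exists, $c_0\le D<\infty$, and the finite-dimensional distributions of $\Y^L$ converge, as $L\to\infty$, to those of
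\begin{equation}\label{ew}
\Y_t(\vf)=\nu\int_0^t\!\int_{\R^3}\big(e^{D(t-s)\Delta}\vf\big)(x)\,\beta(ds,dx).
\end{equation}
This is the solution of $d\Y=D\Delta\Y\,dt+\nu\,d\beta$, $\Y_0=0$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{t:ew}.}
We have to replace $\psi(X)$ by $DX$ in the equation, with an error smaller than the fluctuations. At time $T$ these have size $\delta$. We do this first for differences of stationary solutions (Lemma \ref{l:ref}), then for $X_0^\rho-X^\rho$ (Lemma \ref{l:lin}), and finally for the solution itself (Lemma \ref{l:bg}). Write
\[
\av f(t,x)=\frac1R\int_t^{t+R}\bar f(s,x)\,ds .
\]
If $(z,v,0)$ is a triple on $[t,t+R]$ with $\E|v|+\E z^2\le T^{0+}\delta$, then \eqref{ker} and Doob's inequality give
\begin{equation}\label{slow}
\E\sup_{0\le s\le R}|\bar z(t+s)-\bar z(t)|\le T^{0+}R^{-1}(\delta+\delta^{1/2})=o(\delta).
\end{equation}

\begin{lemma}\label{l:ref}
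For almost every $\rho\in I$, $D=\Psi'(\rho)$ exists in $[c_0,\infty)$ and, for every $\theta\in\R$, as $T\to\infty$,
\begin{equation}\label{ref}
\E\big|\av{X^{\rho+\theta\delta}-X^\rho}-\theta\delta\big|+\E\big|\av{\psi(X^{\rho+\theta\delta})-\psi(X^\rho)}-D\theta\delta\big|=o(\delta).
\end{equation}
\end{lemma}

\begin{proof}
We do not know that $\rho\mapsto X^\rho(t,x)$ is absolutely continuous, so we work with its Stieltjes measure. The argument adapts the method of the environment seen from a particle \cite{KV}.

For rational $\rho$, choose finite $\F_0$-measurable versions of $X^\rho(0,0)$ which are nondecreasing in $\rho$ for every $\omega$. Take right limits in $\rho$, and put $X^\rho(t,x)=X^\rho(0,0)\circ\tau_{t,x}$. Since $\E|X^\rho-X^{\rho'}|=|\rho-\rho'|$, this is a version of $X^\rho$ for each $\rho$. Define random measures on $I$ by
\[
\mw(t,x)=d_\rho X^\rho(t,x),\qquad \mv(t,x)=d_\rho\psi(X^\rho(t,x)).
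\]
As $\psi$ is locally Lipschitz, $\mv\ll\mw$. For a function $G$ on $\Omega\times I$, write $\mw[G]=\int G\,d\mw$, $\mv[G]=\int G\,d\mv$ and $G_t(\omega,\rho)=G(\tau_{t,0}\omega,\rho)$.

Let $\J_s$ consist of the sets in $\F_s\otimes\mathcal B(I)$ which are invariant under the spatial shifts of $\omega$. If $G$ is bounded and $\J_s$-measurable, then
\begin{equation}\label{label}
(\mw[G],\mv[G],0)\ \text{ is a triple on }[s,\infty).
\end{equation}
Indeed, \eqref{triple} holds when $G$ is the indicator of $E\times(\rho,\rho']$ with $E\in\F_s$. By a monotone class argument, it holds for every bounded $\F_s\otimes\mathcal B(I)$-measurable $G$. Spatial invariance of $G$ gives homogeneity. In particular, $\E\mw[G](t)$ is constant for $t\ge s$.

Define a finite measure on $\F_0\otimes\mathcal B(I)$ by $\mu(G)=\E(\vt*\mw[G])(0,0)$. If $G$ is $\J_0$-measurable, then $\mu(G)=\E\mw[G](0)$ and, for $t\ge0$,
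\[
\mu(G_{-t})=\E\mw[G_{-t}](0)=\E\mw[G_{-t}](-t)=\mu(G).
\]
So the backward time shifts preserve $\mu$ on $\J_0$. Let $\alpha\ge0$ be the $\J_0$-measurable density defined by $\mu(\alpha G)=\E\mv[G](0)$ for all bounded $\J_0$-measurable $G$. Set
\[
\alpha^n=\frac1n\int_0^n(\alpha_{-s}\wedge n)\,ds,\qquad a=\sup_{M\in\mathbb N}\ \limsup_{n\to\infty}\frac1n\int_0^n(\alpha_{-s}\wedge M)\,ds .
\]
The function $a$ is invariant under all shifts, and hence $\J_s$-measurable for every $s$. By Birkhoff's theorem, it is the conditional expectation of $\alpha$ given the invariant sets, and $\alpha^n\to a$ in $L^1(\mu)$.

If $\Gamma\in\J_0$ is invariant under all shifts, then $(\mw[\one_\Gamma],\mv[\one_\Gamma],0)$ is a stationary triple. By \eqref{low2}, $\mu(a\one_\Gamma)\ge c_0\mu(\Gamma)$. It follows that $a\ge c_0$ $\mu$-a.e., and that $\Psi(\rho)-c_0\rho$ is nondecreasing.

\medskip\noindent\textbf{Claim 1.} \emph{Let $\sigma(t,x)=\mv(t,x)-\alpha_t\mw(t,x)$. The expected total variation of $(\vt_n*\vt*\sigma)(0,0)$ tends to $0$ as $n\to\infty$.}

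\smallskip
Identify $f\in L^1(\mu)$ with the random measure $f\cdot(\vt*\mw)(0,0)$, so that the norm becomes the expected total variation. By \eqref{ker}, the measures $(\vt*\mw)(0,x)$, $x\in\R^3$, are equivalent. The spatial shifts therefore act on $L^1(\mu)$ by isometries $S_x$.

Suppose $G\in L^\infty(\mu)$ annihilates all the elements $f-S_yf$. Then $G$ is $\mu$-a.e. invariant under each spatial shift. So it agrees a.e. with the $\J_0$-measurable function $\limsup_n\int\vt_n(x)\,G(\tau_{0,x}\omega,\rho)\,dx$. By the definition of $\alpha$, $G$ annihilates $(\vt*\sigma)(0,0)$. By the Hahn--Banach theorem, this element lies in the closed span of the $f-S_yf$. The contractions $\int\vt_n(x)S_x\,dx$ tend to zero on each $f-S_yf$, and Claim 1 follows.

\medskip
Consider the finite measures on $I$ given by
\begin{align*}
e_n(J)&=\E\,|(\vt_n*\vt*\sigma)(0,0)|(J)+\mu\big(\one_J(\alpha-n)^+\big)+\mu\big(\one_J|\alpha^n-a|\big),\\
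h_n(J)&=\mu\big(\one_J\,a\one_{a\ge n}\big).
\end{align*}
Their total masses tend to $0$. By Lebesgue's differentiation theorem and Fatou's lemma, for almost every $\rho$ the derivatives $\Psi'(\rho)$, $e_n'(\rho)$ and $h_n'(\rho)$ all exist and are finite, and
\begin{equation}\label{good}
\liminf_ne_n'(\rho)=\liminf_nh_n'(\rho)=0 .
\end{equation}
Fix such a $\rho<\rho_*$ and $\theta\ne0$. Let $J$ be the half-open interval with endpoints $\rho$ and $\rho+\theta\delta$. Then $\E\mw(J)=|\theta|\delta$, $\E\mv(J)=D|\theta|\delta+o(\delta)$, and $\E\mw(J)^2\le T^{0+}\delta$.

\medskip\noindent\textbf{Claim 2.} \emph{Uniformly over the shift-invariant sets $\Gamma\in\J_0$ contained in $\Omega\times J$,}
\[
\E\big|\av{\mv[\one_\Gamma]}-\av{\mw[a\one_\Gamma]}\big|=o(\delta).
\]

Fix $n$. Inside $\av{\cdot}$ we replace $\mv[\one_\Gamma](t)$ successively by
\[
\mw[\alpha_t\one_\Gamma](t),\qquad \mw[(\alpha_t\wedge n)\one_\Gamma](t),\qquad \mw[\alpha^n_t\one_\Gamma](t),\qquad \mw[a\one_\Gamma](t).
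\]
We have $|\vt_R-\vt_R*\vt_n*\vt|_1\le Cn/R$ and $\E|\sigma|(J)\le2\,\E\mv(J)=O(\delta)$. So the first, second and fourth replacements together cost at most $e_n(J)+o(\delta)$ in $L^1(\Omega)$.

For the third, put $G=(\alpha\wedge n)\one_\Gamma$. Then
\[
\mw[\alpha_t^n\one_\Gamma](t)=\frac1n\int_0^n\mw[G_{t-s}](t)\,ds .
\]
By \eqref{label} and \eqref{slow}, $\ov{\mw[G_{t-s}]}(t)$ differs from $\ov{\mw[G_{t-s}]}(t-s)$ by $o(\delta)$ in $L^1(\Omega)$. Shifting the time window in $\av\cdot$ by $s\le n$ costs at most $2n^2|\theta|\delta/R$.

The total error is thus at most $|\theta|\delta\,e_n'(\rho)+o(\delta)$ for each $n$. Claim 2 follows from \eqref{good}.

\medskip
Now fix an integer $M>c_0$ and $\gamma\in(0,1)$. Divide $[c_0,M)$ into finitely many intervals $[D_i,D_{i+1})$ of length at most $\gamma$. Put
\[
\Gamma_i=\{D_i\le a<D_{i+1}\}\cap(\Omega\times J),\qquad z_i=\mw[\one_{\Gamma_i}],\qquad G_i=\av{\mv[\one_{\Gamma_i}]-D_iz_i}.
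\]
By Claim 2, $\E|G_i|\le\gamma\,\E z_i+o(\delta)$. Duhamel's formula, with $\mathcal R_\lambda=(\lambda+\partial_t-D_i\Delta)^{-1}$, gives
\[
\av{z_i}-\E z_i=\lambda\mathcal R_\lambda\big(\av{z_i}-\E z_i\big)+\Delta\mathcal R_\lambda G_i+\Big\langle\int_{-\infty}^te^{(t-s)(D_i\Delta-\lambda)}(z_i\,dW)\Big\rangle .
\]
As $\lambda\to0$, the first term tends to $0$ in $L^1(\Omega)$, by ergodicity. The second moment of the third term is at most
\[
|Q|_1\,\E z_i^2\int_0^\infty|e^{D_is\Delta}\vt_R|_2^2\,ds\le T^{0+}\delta/R=o(\delta^2).
\]
Since $z_i\ge0$, we have $(\E z_i-\av{z_i})^+\le\E z_i$. Hence \eqref{weak} yields, for every $b>0$,
\[
\E|\av{z_i}-\E z_i|=2\,\E(\E z_i-\av{z_i})^+\le2b+\frac{C\,\E z_i\,\E|G_i|}b+o(\delta).
\]
Minimizing in $b$, we get $\E|\av{z_i}-\E z_i|\le C\sqrt\gamma\,\E z_i+o(\delta)$. Summing over $i$ and adding the contribution of $\{a\ge M\}$, we obtain
\[
\E|\av{\mw(J)}-\E\mw(J)|+\E|\av{\mv(J)}-\E\mv(J)|\le\big(CM\sqrt\gamma+4h_M'(\rho)\big)|\theta|\delta+o(\delta).
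\]
Divide by $\delta$ and let first $T\to\infty$, then $\gamma\to0$, and then $M\to\infty$ along a sequence given by \eqref{good}. This proves \eqref{ref}.
\end{proof}

From now on, $\rho$ is as in Lemma \ref{l:ref}. We need to know that the difference of two solutions does not concentrate where $\psi'$ is large.

\begin{lemma}\label{l:up}
Let $X,X'$ be admissible with the same density. Put $Y=X+X'$ and $\zeta=\vt_{\sqrt T}$. Then
\begin{equation}\label{up}
\Big\|\int_{6T}^{8T}\!\!\int\zeta\,(1+Y^m)|w|\,dx\,dt\Big\|_{7/4}\le CT\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=|w|$, $v=|u|$ and $P=\psi(X)+\psi(X')$. Then $v\le mY^{m-1}z$, $P\ge cY^m$, and $(Y,P,0)$ is a triple. Let $\kappa$ be the probability density proportional to $g\one_{B_{r_0}}$, and set
\[
k=k_R+\kappa*k_R,\qquad V=k*Y\ge0 .
\]
We have $k\le2g$, so $kQ\le C\kappa$. Also $\Delta k\le C\chi_R-\delta_0-\kappa$ as measures.

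Apply the product rule to mollifications of $z$ and $V$, drop the nonpositive term containing $dA$, and remove the mollification. This gives
\[
d\int\zeta zV\le\int\big[v\,\Delta(\zeta V)+\zeta z\,\Delta k*P+\zeta z\,(kQ)*Y\big]dx\,dt+d\mathcal M,
\]
where $d\mathcal M=\int(\zeta zV+Y\,k*(\zeta z))\,dW$. Since $m>1$, Young's and Jensen's inequalities give
\[
(kQ)*Y\le\kappa*P+C,\qquad v\,\Delta V\le Cv\,\chi_R*Y\le\tfrac12zP+Cz\,\chi_R*P .
\]
Therefore, with space-time integrals over $[6T,8T]\times\R^3$,
\begin{multline*}
\frac12\iint\zeta z(1+P)\le\int\zeta zV\Big|_{t=6T}+\mathcal M(8T)-\mathcal M(6T)\\
+C\iint\zeta z\,(1+\chi_R*P)+C\iint\zeta v\Big(\frac{|\nabla V|}{\sqrt T}+\frac VT\Big).
\end{multline*}

We estimate the terms on the right in $L^{7/4}(\Omega)$, recalling that $T\delta=T^{3/4}$. By \eqref{green}, $V/R^2$ and $|\nabla V|/R$ have bounded moments of all orders. So the boundary term is $O(T^{2/3})$. The martingale is $O(T^{1/2}R^2|\zeta|_2)=O(T^{5/12})$.

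The functions $\zeta$ and $\chi_R*P$ change by a bounded factor over distances $R$, and the average of $z$ over a ball of radius $R$ is at most $C\bar z$. Hence
\[
\iint\zeta z(1+\chi_R*P)\le C\iint\zeta\bar z(1+\chi_R*P).
\]
By H\"older's inequality and \eqref{rel}, the norm of this term is at most $C\int_{6T}^{8T}\|\bar z\|_2\|1+P\|_{14}\,dt\le CT\delta$.

The last term is at most $T^{-1/6}\iint\zeta z\,\Theta$, where $\Theta$ has bounded moments of all orders. Splitting at $\Theta=T^{1/12}$ and using the preceding bound, we see that it is $o(T\delta)$.
\end{proof}

Let $\mathcal T_L$ be the set of Lipschitz functions $\phi$ on $\R\times\R^3$ such that
\[
|\phi|+L|\nabla\phi|+L^2|\partial_t\phi|\le L^{-3}(1+|x|/L)^{-4}.
\]
This class is invariant under time shifts. Put $F(r)=\psi(r)-Dr$.

\begin{lemma}\label{l:lin}
There is a bounded function $\ell$ on $[8,\infty)$, tending to $0$ at infinity, such that for all $L\ge\sqrt T$ and $\phi\in\mathcal T_L$,
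\begin{equation}\label{lin}
\Big\|\int_{6T}^{7T}\!\!\int\phi\,\big(F(X_0^\rho)-F(X^\rho)\big)dx\,dt\Big\|_{3/2}\le\ell(T)\,T^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
We use Minty's device \cite{Min}, with the stationary solutions in the role of constants. Let $(w,u)$ correspond to the pair $(X_0^\rho,X^\rho)$, and $(w_\theta,u_\theta)$ to the pair $(X_0^\rho,X^{\rho+\theta\delta})$. Choose $t$ uniformly in $[6T,7T]$, independently of the noise, and evaluate $\av\cdot$ at $(t,0)$. The symbol $o_P$ refers to convergence in probability on this product space.

By \eqref{rel}, $\av w/\delta$ is tight, and $\E|w_\theta|\le C_\theta\delta$ on $[6T,8T]$. For each fixed $\theta$, \eqref{slow}, \eqref{ref} and \eqref{seg} give
\begin{gather}
\sup_{0\le s\le R}\big|\bar w_\theta(t+s)-(\av w-\theta\delta)\big|=o_P(\delta),\qquad \av{u_\theta}=\av u-D\theta\delta+o_P(\delta),\label{m1}\\
\frac1R\int_t^{t+R}\big(\ov{u_\theta^+}\;\ov{w_\theta^-}+\ov{u_\theta^-}\;\ov{w_\theta^+}\big)ds=o_P(\delta^2).\label{m2}
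\end{gather}
For \eqref{m2} we used that $T^{-1/3+}\delta=o(\delta^2)$.

Fix $\gamma>0$ and consider the event $\av w\le(\theta-\gamma)\delta$. By \eqref{m1}, up to a set of vanishing probability, we have on this event $\ov{w_\theta^-}\ge\gamma\delta/2$ throughout $[t,t+R]$. By \eqref{m2}, $\av{u_\theta}\le\av{u_\theta^+}=o_P(\delta)$ there. Thus
\[
\av u\le D\theta\delta+o_P(\delta)\quad\text{on }\{\av w\le(\theta-\gamma)\delta\}.
\]
Symmetrically, $\av u\ge D\theta\delta-o_P(\delta)$ on $\{\av w\ge(\theta+\gamma)\delta\}$. Let $\theta$ run through a large finite subset of $\gamma\mathbb Z$, use the tightness of $\av w/\delta$, and let $\gamma\to0$. We conclude that $\av{u-Dw}=o_P(\delta)$.

For every $K\ge1$ we have $|u|\le mK^{m-1}|w|+mK^{-1}Y^m|w|$. By \eqref{rel}, $\av{|w|}/\delta$ is bounded in $L^2$. By \eqref{up}, $\av{Y^m|w|}/\delta$ is bounded in $L^1$. So $\av{u-Dw}/\delta$ is uniformly integrable, and
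\[
\int_{6T}^{7T}\E|\av{u-Dw}|\,dt=o(T\delta).
\]
Replacing $u-Dw$ by $\av{u-Dw}$ in the integral in \eqref{lin} changes it by at most $(TR/L+R)T^{0+}\delta=o(T\delta)$ in $L^1(\Omega)$. That integral is therefore $o(T\delta)$ in $L^1(\Omega)$, uniformly in $L$ and $\phi$.

Since $L\ge\sqrt T$, the weight $L^{-3}(1+|x|/L)^{-4}$ is at most $C$ times its convolution with $\vt_{\sqrt T}$. By \eqref{up}, homogeneity and Minkowski's inequality, the integral is $O(T\delta)$ in $L^{7/4}(\Omega)$. Interpolation gives \eqref{lin}.
\end{proof}

The next statement is a Boltzmann--Gibbs principle, in the terminology of \cite{BrR}.

\begin{lemma}\label{l:bg}
Uniformly in $0\le S\le L^2$, and in $\phi\in\mathcal T_L$ such that $\int\phi(t,x)\,dx=0$ for all $t$,
\begin{equation}\label{bg}
\Big\|\int_0^S\!\!\int\phi\,F(X_0^\rho)\,dx\,dt\Big\|_{3/2}=o(L^{3/2})\quad\text{as }L\to\infty .
\end{equation}
\end{lemma}

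\begin{proof}
Apart from an initial piece of bounded length, $[0,S]$ is a union of intervals $[6T,7T]$ with $T\ge8$ in geometric progression. By \eqref{lin}, we may therefore replace $X_0^\rho$ by $X^\rho$. Next, apart from a piece of bounded length, $[0,S]$ is a union of intervals of distinct lengths $2^N$, $N\ge3$. By stationarity, it suffices to show that
\begin{equation}\label{bg2}
\Big\|\int_0^{2^N}\!\!\!\int\phi\,F(X^\rho)\Big\|_{3/2}=o(2^{3N/4})\quad\text{as }N\to\infty,\ \text{uniformly for }L^2\ge2^N .
\end{equation}

For $n\ge3$, define a field which is restarted on each dyadic block:
\[
X^{(n)}(t)=X^\rho_{(j-6)2^n}(t)\quad\text{for }j2^n\le t<(j+1)2^n .
\]
Then
\[
F(X^\rho)=F(X^{(3)})+\sum_{n=4}^{N}\big(F(X^{(n)})-F(X^{(n-1)})\big)+\big(F(X^\rho)-F(X^{(N)})\big).
\]
By \eqref{lin}, the last term contributes at most $\ell(2^N)2^{3N/4}$.

Let $\xi_{n,j}$ be the integral of $\phi\,(F(X^{(n)})-F(X^{(n-1)}))$ over the $j$th block of length $2^n$. It is centred, because the fields are homogeneous and $\int\phi\,dx=0$. It depends only on the noise in $[(j-6)2^n,(j+1)2^n]$. So the $\xi_{n,j}$ with $j$ in one residue class modulo $7$ are independent. Comparing both restarted fields with $X^\rho$ by \eqref{lin}, we get
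\[
\|\xi_{n,j}\|_{3/2}\le\ell_n2^{3n/4},\qquad \ell_n=\ell(2^n)+2\ell(2^{n-1})\to0 .
\]
For independent centred variables, $\E|\sum\xi_j|^{3/2}\le2\sum\E|\xi_j|^{3/2}$ \cite{vBE}. Hence
\[
\Big\|\sum_j\xi_{n,j}\Big\|_{3/2}\le C\,2^{2(N-n)/3}\,\ell_n2^{3n/4}=C\,2^{3N/4}\,\ell_n2^{-(N-n)/12}.
\]
The sum of these bounds over $n\le N$ is $o(2^{3N/4})$. In the same way, $F(X^{(3)})$ contributes $O(2^{2N/3})$. This proves \eqref{bg2}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t:ew} (continued).}
Write $X=X_0^\rho$ and $\vf_s=e^{D(t-s)\Delta}\vf$ for $0\le s\le t$. Testing the equation with $L^{-5/2}\vf_{s/L^2}(x/L)$, we obtain
\[
\Y_t^L(\vf)=L^{-5/2}\int_0^{L^2t}\!\!\!\int\vf_{s/L^2}\Big(\frac xL\Big)X\,dW+L^{-3/2}\int_0^{L^2t}\!\!\!\int L^{-3}(\Delta\vf_{s/L^2})\Big(\frac xL\Big)F(X)\,dx\,ds .
\]
The test function in the last integral has spatial mean zero. Extended as a constant in time, it is a fixed multiple of an element of $\mathcal T_{L'}$, where $L'=L\max(1,\sqrt t)$. By Lemma \ref{l:bg}, the last term tends to $0$ in probability.

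A finite sum $\sum_i\Y^L_{t_i}(\vf^i)$ is thus, up to a vanishing error, the terminal value of a single continuous martingale of the above form, with $\vf_s$ replaced by
\[
f_s=\sum_i\one_{s\le t_i}\,e^{D(t_i-s)\Delta}\vf^i .
\]
Its quadratic variation is
\[
\int_0^\infty\!\!\iint f_s(x)\,f_s(x+y/L)\,Q(y)\,X(L^2s,Lx)\,X(L^2s,Lx+y)\,dy\,dx\,ds .
\]
By Theorem \ref{t:stat}, we may replace $X$ here by $X^\rho$, with an error tending to $0$ in $L^1(\Omega)$. By the spatial ergodic theorem and dominated convergence, the result converges in $L^1(\Omega)$ to $\nu^2\int_0^\infty|f_s|_2^2\,ds$. The central limit theorem for continuous martingales shows that $\sum_i\Y^L_{t_i}(\vf^i)$ converges to the centred Gaussian law with this variance. This is the law of $\sum_i\Y_{t_i}(\vf^i)$. Since $\rho_*$ was arbitrary, the theorem is proved. \qed

\begin{corollary}\label{c:gff}
Let $\rho$ be as in Theorem \ref{t:ew}. Then $L^{1/2}(X^\rho(L^2t,Lx)-\rho)$ converges, in finite-dimensional distributions, to the field \eqref{ew} with the time integral extended to $(-\infty,t]$. At a fixed time, this is the Gaussian free field with covariance
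\[
\frac{\nu^2}{8\pi D\,|x-y|}.
\]
Moreover, the rate in \eqref{rate} is exact:
\[
\liminf_{t\to\infty}\ t^{1/4}\,\E|X_0^\rho(t)-X^\rho(t)|>0 .
\]
\end{corollary}

\begin{proof}
By \eqref{rate}, the rescaled fields built from $X^\rho$ and from $X^\rho_{-sL^2}$, tested against $\vf$ at time $t$, differ in $L^1(\Omega)$ by at most $C|\vf|_1(t+s)^{-1/4}$, uniformly in $L$. Apply Theorem \ref{t:ew} to the second field and let $s\to\infty$. The limiting covariance at a fixed time is the kernel of $\nu^2\int_0^\infty e^{2Ds\Delta}ds$, namely $\nu^2g/(2D)$.

If the lower limit were $0$, the rescaled fields built from $X_0^\rho$ and $X^\rho$ would have the same limit at time $1$ along a sequence $L\to\infty$. But the two limits have different variances.
\end{proof}

\begin{remark}\label{r:end}
A null set of densities is discarded only in Lemma \ref{l:ref}, through Lebesgue's differentiation theorem. Theorem \ref{t:stat} holds for every $\rho$. The dimension is used in two essential places. In dimension $d$ one would have $\delta=T^{(2-d)/4}$ and $R=T^{1/d}$. Lemmas \ref{l:rel} and \ref{l:lin} need $R^2/T$ to be polynomially smaller than $\delta$. Lemma \ref{l:bg} needs $T\delta$ to be polynomially larger than $T^{1/2}$. For $d\ge3$, each of these conditions forces $d=3$.
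\end{remark}

\begin{thebibliography}{99}\small

\bibitem{vBE} B. von Bahr, C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, Ann. Math. Statist. 36 (1965).

\bibitem{BR} V. Barbu, M. R\"ockner, On a random scaled porous media equation, J. Differential Equations 251 (2011).

\bibitem{BRR} V. Barbu, M. R\"ockner, F. Russo, Stochastic porous media equations in $\R^d$, J. Math. Pures Appl. 103 (2015); arXiv:1312.6234.

\bibitem{BL} M. Bramson, J. L. Lebowitz, Spatial structure in diffusion-limited two-particle reactions, J. Stat. Phys. 65 (1991).

\bibitem{BrR} T. Brox, H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, Ann. Probab. 12 (1984).

\bibitem{Cal} A. P. Calder\'on, Ergodic theory and translation-invariant operators, Proc. Nat. Acad. Sci. USA 59 (1968).

\bibitem{CNN} C. Cosco, S. Nakajima, M. Nakashima, Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$, Stochastic Process. Appl. 151 (2022).

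\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, B. Gess, Entropy solutions for stochastic porous media equations, J. Differential Equations 266 (2019).

\bibitem{DGT} K. Dareiotis, B. Gess, P. Tsatsoulis, Ergodicity for stochastic porous media equations with multiplicative noise, SIAM J. Math. Anal. 52 (2020).

\bibitem{FR} E. B. Fabes, N. M. Rivi\`ere, Singular integrals with mixed homogeneity, Studia Math. 27 (1966).

\bibitem{GHL} L. Gerolla, M. Hairer, X.-M. Li, Fluctuations of stochastic PDEs with long-range correlations, arXiv:2303.09811.

\bibitem{Gess} B. Gess, Random attractors for stochastic porous media equations perturbed by space-time linear multiplicative noise, Ann. Probab. 42 (2014).

\bibitem{GOS} G. Giacomin, S. Olla, H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, Ann. Probab. 29 (2001).

\bibitem{GL} Y. Gu, J. Li, Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher, SIAM J. Math. Anal. 52 (2020).

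\bibitem{GRZ} Y. Gu, L. Ryzhik, O. Zeitouni, The Edwards--Wilkinson limit of the random heat equation in dimensions three and higher, Comm. Math. Phys. 363 (2018).

\bibitem{Har} T. E. Harris, A lower bound for the critical probability in a certain percolation process, Proc. Cambridge Philos. Soc. 56 (1960).

\bibitem{Junk} S. Junk, Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase, arXiv:2202.02907.

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).

\bibitem{Kry} N. V. Krylov, A parabolic Littlewood--Paley inequality with applications to parabolic equations, Topol. Methods Nonlinear Anal. 4 (1994).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.

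\bibitem{Lig} T. M. Liggett, Coupling the simple exclusion process, Ann. Probab. 4 (1976).

\bibitem{LZ} D. Lygkonis, N. Zygouras, Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$, arXiv:2005.12706.

\bibitem{Min} G. J. Minty, Monotone (nonlinear) operators in Hilbert space, Duke Math. J. 29 (1962).

\bibitem{MSZ} C. Mukherjee, A. Shamov, O. Zeitouni, Weak and strong disorder for the stochastic heat equation and continuous directed polymers in $d\ge3$, Electron. Commun. Probab. 21 (2016).

\bibitem{NS} A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997).

\bibitem{Rez} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, Comm. Math. Phys. 140 (1991).

\end{thebibliography}
\end{document}
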